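\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\SL{\mathrm{SL}(2,\Z)}

\begin{document}

\title[Finite orbits and finite-gap potentials]{Finite mapping class group orbits
on the punctured torus, Calogero--Moser system and finite-gap potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the rank $n$ local systems on the once punctured torus whose local
monodromy is $t$ times a pseudo-reflection. When $t$ is not a root of unity,
we determine, for every $n$, those which have a finite orbit under the mapping
class group. They are in bijection with the elliptic finite-gap potentials whose
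poles are torsion sections. We list these potentials: up to isogeny and
translation, they are the Darboux--Treibich--Verdier potentials and one further
series, which starts in rank $15$. This gives all algebraic solutions of the
non autonomous elliptic Calogero--Moser system with irrational coupling, for
any number of particles.
\end{abstract}

\maketitle
\tableofcontents

\section*{Motivations}

Let $\wp$ be the Weierstrass function of the curve $X_\tau=\C/(\Z+\tau\Z)$,
$\tau\in\mathbb H$. The non autonomous elliptic Calogero--Moser system
\begin{equation}\label{CM}
(2\pi i)^2\,\frac{d^2q_j}{d\tau^2}=\nu^2\sum_{k\neq j}\wp'(q_j-q_k),
\qquad j=1,\dots,n,
\end{equation}
governs the isomonodromic deformations of rank $n$ connections on $X_\tau$ with
one simple pole, whose residue is the scalar $\nu$ plus a matrix of rank one
\cite{LO,Ta}. For $n=2$ it reduces to a Painlev\'e VI equation. The first
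question about such a system is: {\it which of its solutions are algebraic?}

On the monodromy side, algebraic deformations correspond to finite orbits
(see \cite{CH}). We thus meet the general problem surveyed in \cite{Li}:
{\it which local systems on a punctured surface have a finite orbit under the
mapping class group?}

In rank two, this has been extensively studied. The four-punctured sphere was
settled by Lisovyy and Tykhyy \cite{LT}, after Dubrovin and Mazzocco \cite{DM}
and many others. Surfaces of positive genus are treated by Biswas, Gupta, Mj and
Whang \cite{BGMW}. Spheres with more punctures are treated by Lam, Landesman and
Litt \cite{LLL} when some local monodromy has infinite order, and by Bronstein
and Maret \cite{BM} in general. Beyond rank two, fixed points in
$\mathrm{PU}(2,1)$ are studied in \cite{BLM}, and Landesman and Litt \cite{LL}
prove that in genus $g$ and rank less than $\sqrt{g+1}$ a finite orbit has finite
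monodromy. For a given surface, all these results concern bounded rank.

In this paper the surface is the once punctured torus and the rank is
arbitrary. We answer both questions for the local systems attached to
(\ref{CM}), for every irrational $\nu\in\C$.

\section{Result}

Let $\T=\R^2/\Z^2$. We identify $\T$ with $X_\tau$ by
$a=(a_1,a_2)\mapsto z_a=a_1+a_2\tau$. Fix $n\ge2$ and $t=e^{2\pi i\nu}$,
{\it not a root of unity}. Denote by $\mathcal M_n(t)$ the set of isomorphism
classes of rank $n$ local systems on $\T\setminus\{0\}$ whose monodromy $T$
around the puncture satisfies $\mathrm{rank}(T-t)=1$:
$$\mathcal M_n(t)=\{(A,B)\in\mathrm{GL}(n,\C)^2\ ;\
\mathrm{rank}(ABA^{-1}B^{-1}-t)=1\}/\text{conjugacy}.$$
The mapping class group $\SL$ acts on this set. The remaining eigenvalue of $T$
is $t^{1-n}$. Every $\rho\in\mathcal M_n(t)$ is irreducible: otherwise $T$ would
be the scalar $t$ on a non zero subrepresentation or quotient, where its
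determinant is $1$.

For each $\tau$, there is a unique logarithmic connection $(E_\tau,\nabla_\tau)$
on $X_\tau$ with monodromy $\rho$ and with residual eigenvalues
$\nu,\dots,\nu,(1-n)\nu$ at $0$ \cite{De}. Here the residue of $d-\Omega$ is that
of $\Omega$. We call it a {\bf Lam\'e connection}. The name is used in \cite{Lo}
for $n=2$, where the variation of $E_\tau$ is shown to be a Painlev\'e VI
transcendent. We shall see that $E_\tau$ is an iterated extension of line bundles
$\mathcal O([q_j]-[0])$, and we define the {\bf divisor} of $\rho$ by
$$D_\rho(\tau)=[q_1]+\dots+[q_n].$$

A {\bf configuration} is a non zero $\Z^2$-periodic function
$m:\Q^2\to\Z_{\ge0}$ whose support is finite modulo $\Z^2$. We set
$$w(a)=\frac{m(a)(m(a)+1)}2,\qquad D_m(\tau)=\sum_{a\in\Q^2/\Z^2}w(a)\,[z_a].$$
The {\bf degree} of $m$ is that of $D_m$. Two kinds of configurations will occur.
In both, $c\in\Q^2$ is a point and $L$ is a lattice with
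$\Z^2\subset L\subset\Q^2$.
\begin{itemize}
\item {\bf Type I:} $m$ is $L$-periodic and supported in $c+\frac12L$. It is thus
given by four arbitrary integers $\ge0$, not all zero.
\item {\bf Type II:} for an integer $k\ge1$ and a lattice $L'$ with
$L\subsetneq L'\subset\frac13L$,
$$m=\begin{cases}3k+1&\text{on }c+L,\\ k&\text{on }c+(\frac12L\setminus L),\\
1&\text{on }c+(L'\setminus L),\\0&\text{elsewhere.}\end{cases}$$
The degree is $[L:\Z^2]\,\big(6k(k+1)+[L':L]\big)\ge15$.
\end{itemize}

\begin{thm}\label{T:main}
Let $n\ge2$ and assume that $t$ is not a root of unity. A local system
$\rho\in\mathcal M_n(t)$ has a finite $\SL$-orbit if, and only if, there is a
configuration $m$ such that $D_\rho(\tau)=D_m(\tau)$ for all $\tau$. The map
$\rho\mapsto m$ is an $\SL$-equivariant bijection from the set of these local
systems onto the set of configurations of degree $n$ of type I or II.
\end{thm}

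For $n=2$, the divisor consists of two points differing by a half-period, and we
recover the dihedral orbits of \cite{BGMW}. For $n=3$ it is, up to translation, a
triple point, the three points of order two, or a subgroup of order three. We do
not treat roots of unity $t$. There, finite monodromy groups give further orbits,
already for $n=2$.

The proof has three parts. We first assume that $\nu$ is transcendental and
compute in two ways the canonical height of the divisor of a finite orbit. It is
a rational number, and it is $\nu^2$ times an algebraic number. So it vanishes,
and the divisor is torsion. Next, we show that a torsion divisor comes from a
local system exactly when it is the polar divisor of a finite-gap potential for
every $\tau$. Finally we classify these potentials, by restricting them to the
lines of $\Q^2$. The Gelfond--Schneider theorem and an automorphism of $\C$ remove
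the assumption on $\nu$.

\begin{cor}\label{C:finite}
Up to twisting by finite order characters of $\pi_1(\T)$, there are finitely many
points with finite orbit in $\mathcal M_n(t)$. After such a twist, each of them is
invariant under the elliptic involution.
\end{cor}

A solution of (\ref{CM}) is {\bf algebraic} when the graphs of the $q_j$ lie on an
algebraic curve in the universal elliptic curve over some modular curve.

\begin{cor}\label{C:CM}
Let $\nu\in\C\setminus\Q$. The algebraic solutions of (\ref{CM}) are given by
$q_j=z_{a_j}$, where $\{a_1,\dots,a_n\}\subset\Q^2/\Z^2$ is a translate of
$L/\Z^2$ or of $(\frac12L\setminus L)/\Z^2$, for some lattice $L\supset\Z^2$.
\end{cor}

\section{The main construction: divisor of a Lam\'e connection}\label{S:divisor}

We need the isomonodromy equations in a form which remains valid when points of
the divisor collide. We use {\bf Calogero--Moser pairs}, that is, pairs of square
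matrices $(Q,Z)$ such that
$$[Q,Z]+I=uv$$
for a column $u$ and a row $v$. The facts we need about them are gathered in
section \ref{S:pairs}.

\subsection{The underlying bundle}

\begin{lem}
The bundle $E$ of a Lam\'e connection is semistable of degree zero.
\end{lem}

\begin{proof}
The residue is $\nu(I-uv)$ and has trace zero, so $\deg E=0$. Assume that $E$ is
unstable. Let $F\subset F'$ be the terms of its Harder--Narasimhan filtration
made of the slopes $>0$ and $\ge0$. Both are non zero and different from $E$.

The connection induces an $\mathcal O$-linear map $F\to(E/F')([0])$, whose residue
is induced by $-\nu uv$. A subsheaf $F_-\subset F$ of colength at most one is
therefore sent into $E/F'$. Quotient bundles of $F_-$ have degree $\ge0$, whereas
non zero subsheaves of $E/F'$ have degree $<0$. Hence the map is zero, and so is
its residue. This means that $v$ vanishes on the fibre $F_0$, or that $u\in F'_0$.

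In the first case the second fundamental form $F\to(E/F)([0])$ has no pole, so it
vanishes by comparison of slopes. In the second case the same holds for $F'$.
Both conclusions contradict irreducibility.
\end{proof}

By Atiyah's classification \cite{At}, $E$ is then isomorphic to a bundle $E_Q$,
whose sections are the vector functions satisfying
$$Y(z+1)=Y(z),\qquad Y(z+\tau)=e^{2\pi iQ}Y(z).$$
The divisor is the spectrum of the matrix $Q$ modulo periods. We choose $Q$ so
that no two eigenvalues differ by a non zero period. Let $\theta$ be the odd
Jacobi theta function and set
$$\Phi(z,x)=\frac{x\,\theta'(0)\,\theta(z-x)}{\theta(z)\,\theta(x)}.$$
We have $\Phi(z,0)=1$ and $\Phi(z+\tau,x)=e^{2\pi ix}\Phi(z,x)$, and the residue at
$z=0$ is $-x$. For every matrix $Z$, the formula
\begin{equation}\label{normal}
\nabla=d-\nu\,\Phi(z,\mathrm{ad}\,Q)(Z)\,dz
\end{equation}
thus defines a logarithmic connection on $E_Q$, with residue $-\nu[Q,Z]$. The
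operator $\Phi(z,\mathrm{ad}\,Q)$ is invertible for generic $z$, and
$H^0(\mathrm{End}(E_Q)([0]))$ has dimension $n^2$. So every connection on $E_Q$
with a simple pole at $0$ has the form (\ref{normal}) for a unique $Z$. It is a
Lam\'e connection if, and only if, $(Q,Z)$ is a Calogero--Moser pair.

Suppose that $Q$ is block diagonal, with blocks $Q_1,\dots,Q_r$ having disjoint
spectra. The diagonal blocks $(Q_i,Z_i)$ are Calogero--Moser pairs, with
$[Q_i,Z_i]+I=u_iv_i$. Conversely, any such pairs determine $Z$, because the
equation $Q_iZ_{ik}-Z_{ik}Q_k=u_iv_k$ has a unique solution for $i\ne k$.
Conjugating the pairs, or rescaling $(u_i,v_i)$, gives an isomorphic connection.

\subsection{Isomonodromic deformations}
Set $\wp_0(x)=\wp(x)-x^{-2}$ and $\sigma=\nu\tau/2\pi i$. On $\wp$ and $\wp_0$, a
prime is the derivative in $x$. On matrices, vectors and eigenvalues it is the
derivative in $\sigma$.

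\begin{prop}\label{P:flow}
Write a Lam\'e connection on $X_{\tau_0}$ in block form, each $Q_i$ having a single
eigenvalue. Near $\tau_0$, its isomonodromic deformation is given by
\begin{equation}\label{flow}
\begin{gathered}
Q_i'=Z_i,\qquad Z_i'=F_i(Q_i),\\
F_i(x)=\tr\wp_0'(x-Q_i)+\sum_{k\ne i}\tr\wp'(x-Q_k).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
The system preserves $[Q_i,Z_i]$, so each of its solutions near the given one
defines a family of Lam\'e connections. Take first initial data with simple
eigenvalues $q_1,\dots,q_n$. We can diagonalize $Q$ and make all entries of $u$
and $v$ equal to $1$, so that $Z_{jk}=1/(q_j-q_k)$ for $j\ne k$. If $q_j$ belongs to
the block $Q_i$, the perturbation formulae for a simple eigenvalue give
$q_j'=Z_{jj}$ and
$$q_j''=F_i(q_j)-\sum_{q_k\in\mathrm{Spec}\,Q_i,\ k\ne j}\frac2{(q_j-q_k)^3}
=\sum_{k\ne j}\wp'(q_j-q_k).$$
This is (\ref{CM}). The matrix of (\ref{normal}) then has diagonal entries
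$2\pi i\,dq_j/d\tau$, and its other entries are
$$\nu\,\frac{\theta'(0)\,\theta(z-q_j+q_k)}{\theta(z)\,\theta(q_j-q_k)}.$$
By \cite[section 2.3]{Ta}, with $ig=\nu$, this connection has constant monodromy
along the solutions of (\ref{CM}).

Initial data with simple spectrum are dense (section \ref{S:pairs}). By
continuity, the traces of the monodromy are constant along the given solution too,
and they determine an irreducible representation.
\end{proof}

\begin{cor}\label{C:inj}
The divisor $D_\rho(\tau)$ depends holomorphically on $\tau$. The map
$\rho\mapsto D_\rho$ is injective and $\SL$-equivariant.
\end{cor}

\begin{proof}
Holomorphy follows from (\ref{flow}). The function $D_\rho$ determines the spectra
of the $Q_i(\sigma)$, hence the functions $F_i$. By Lemma \ref{L:traces} it
determines the pairs $(Q_i,Z_i)$ up to conjugacy, hence $\rho$. Finally, each
$\gamma\in\SL$ acts on $\T$ as an isomorphism from $X_\tau$ onto some $X_{\tau'}$,
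and the definition of the divisor is intrinsic.
\end{proof}

\section{Computing the height of an algebraic deformation}\label{S:height}

\begin{prop}\label{P:height}
Assume that $\nu$ is transcendental and that $\rho\in\mathcal M_n(t)$ has a finite
orbit. Then $D_\rho(\tau)=\sum_i n_i[z_{a_i}]$ for some fixed points $a_i\in\Q^2$.
\end{prop}

\begin{proof}
{\bf Step 1: the divisor is algebraic.} Let $\Gamma$ be a finite index subgroup of
the congruence subgroup $\Gamma(3)$ which fixes $\rho$. Let
$\mathcal X\to Y=\mathbb H/\Gamma$ be the universal elliptic curve. The group
$\Gamma$ is free, so the complement of the zero section has fundamental group
$\pi_1(\T\setminus\{0\})\rtimes\Gamma$. Choosing an intertwiner for each free
generator extends $\rho$ to this group. By \cite{De}, the extension is the
monodromy of an algebraic connection on $\mathcal X$, logarithmic along the zero
section, which induces $(E_\tau,\nabla_\tau)$ on each fibre.

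The support of $D_\rho$ is the set of points $q$ such that
$E_\tau\otimes\mathcal O([0]-[q])$ has a section. It is therefore an algebraic
curve, finite over $Y$. On a smooth connected finite cover $C\to Y$, possibly
ramified, we can write $D_\rho=\sum_{i=1}^rn_i[q_i]$ with distinct algebraic
sections $q_i$. Where they do not meet, the block $Q_i$ has the single eigenvalue
$q_i$. Denote $d/d\tau$ by a dot. The trace of (\ref{flow}) reads
\begin{equation}\label{weighted}
-4\pi^2n_i\ddot q_i=\nu^2\frac{\partial V}{\partial q_i},
\qquad V=\sum_{i<k}n_in_k\,\wp(q_i-q_k).
\end{equation}

At a puncture of $C$, after a change of marking, there is a local coordinate $s$
with $e^{2\pi i\tau}=s^\kappa$, and the family is the Tate curve
$\C^*/s^{\kappa\Z}$. An algebraic section is given by a meromorphic germ
$x_i(s)=e^{2\pi iq_i}$. Hence
\begin{equation}\label{cusp}
q_i=b_i\tau+(\text{holomorphic function of }s),\qquad b_i\in\Q.
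\end{equation}

{\bf Step 2: the height is rational.} Write $q_i=\alpha_i+\beta_i\tau$ with
$\alpha_i,\beta_i$ real, and set $y=\im\tau$ and $\xi_i=\dot q_i-\beta_i$. Then
$d\alpha_i+\tau d\beta_i=\xi_i\,d\tau$. It follows that $\xi_i$ does not depend on
the lift of $q_i$, and that it transforms as a modular form of weight one. From
$\partial\xi_i/\partial\bar\tau=\bar\xi_i/(2iy)$ we get
\begin{equation}\label{betti}
d(\xi_i^2\,d\tau)=2\,d\alpha_i\wedge d\beta_i
=\frac{|\xi_i|^2}{y}\,i\,d\tau\wedge d\bar\tau.
\end{equation}
Set $h_i=\int_Cd\alpha_i\wedge d\beta_i\ge0$. Up to normalization, this is the
canonical height of $q_i$ \cite{CDMZ}. We recall why it is rational.

We may assume that $q_i$ is not the zero section. With $\eta$ the Dedekind
function, the N\'eron function
$\lambda_i=\log|\theta(q_i)/\eta|-\pi y\beta_i^2$ is well defined on $C$, outside
the zeros of $q_i$, and
$$\frac{2i}\pi\,\partial\lambda_i=(\xi_i^2-\dot q_i^2)\,d\tau
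+\frac i\pi\,d\log\frac{\theta(q_i)}\eta.$$
This form has differential $2\,d\alpha_i\wedge d\beta_i$. Its period on a
shrinking circle around a zero of $q_i$ tends to an integer. At a puncture,
(\ref{cusp}) gives $\xi_i\to0$ and $\dot q_i\to b_i$. The product formula shows
that $\theta(q_i)/\eta$ is a rational power of $s$ times a unit, so the period
tends to a rational number. By Stokes' formula, $h_i\in\Q$.

{\bf Step 3: a second primitive.} Since $\wp$ has weight two, the form
$$\omega=\Big(\sum_in_i\xi_i^2+\frac{\nu^2}{2\pi^2}V\Big)d\tau$$
is well defined on $C$, a priori outside a finite set. By (\ref{betti}),
$d\omega=2\sum n_i\,d\alpha_i\wedge d\beta_i$.

We claim that $\omega$ is smooth on $C$. Near a given point, choose the lifts $q_i$
so that sections which meet there take the same value in $\C$. By
(\ref{weighted}), the meromorphic function
$\mathcal E=\sum n_i\dot q_i^2+\nu^2V/2\pi^2$ satisfies
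$$d\mathcal E=\frac{\nu^2}{2\pi^2}\sum_{i<k}n_in_k\,
\frac{\partial\wp}{\partial\tau}(q_i-q_k)\,d\tau.$$
As $\partial\wp/\partial\tau=\partial\wp_0/\partial\tau$ has no pole at $x=0$, the
function $\mathcal E$ is holomorphic. The claim follows from
$\omega=\mathcal E\,d\tau+\sum n_i(\beta_i^2\,d\tau-2\beta_i\,dq_i)$.

At a puncture, $V=-4\pi^2\mathcal V$, where $\mathcal V\in\C((s))$ is given, with
$\varphi(x)=x/(1-x)^2$, by
$$\mathcal V=\sum_{i<k}n_in_k\Big(\frac1{12}
+\sum_{l\in\Z}\varphi\big(s^{\kappa l}x_i/x_k\big)
-2\sum_{l\ge1}\varphi(s^{\kappa l})\Big).$$
Let $\mathcal V_0$ be its constant term. Since $\xi_i\to0$, the period of $\omega$
around the puncture tends to $-2\kappa\nu^2\mathcal V_0$. Stokes' formula gives
\begin{equation}\label{sum}
\sum_in_ih_i=\nu^2\sum_{\text{punctures}}\kappa\,\mathcal V_0.
\end{equation}

{\bf Step 4: the numbers $\mathcal V_0$ are algebraic.} Let $\delta$ be any
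derivation of the field $\C$, acting on the coefficients of Laurent series. It is
an $s$-adically continuous derivation of $\C((s))$ which kills $s$. The series
defining $\mathcal V$ has rational coefficients, so
$$\delta\mathcal V=\sum_i\Big(x_i\frac{\partial\mathcal V}{\partial x_i}\Big)
\frac{\delta x_i}{x_i}.$$
By (\ref{weighted}), the first factor is a constant multiple of $\ddot q_i$, which
vanishes at $s=0$ by (\ref{cusp}). The second factor has no pole. Therefore
$\delta\mathcal V_0=0$. A complex number killed by all derivations is algebraic.

The rational number (\ref{sum}) is thus $\nu^2$ times an algebraic number, so it
is zero. By (\ref{betti}) all $\xi_i$ vanish, and the points
$a_i=(\alpha_i,\beta_i)$ are constant. They form a finite $\Gamma$-invariant subset
of $\T$, so they are torsion points.
\end{proof}

\section{Stationary deformations and finite-gap potentials}\label{S:stationary}

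In this section $\nu$ is any irrational number. A configuration $m$ is a
{\bf locus configuration} when, for all $\tau$ and all $a\in\supp m$,
\begin{equation}\label{locus}
\sum_{b\in\Q^2\setminus\{a\}}\frac{w(b)}{(z_b-z_a)^{2j+1}}=0,
\qquad j=1,\dots,m(a).
\end{equation}
By \cite{DG,GW}, these equations say that $2\sum_aw(a)\wp(z-z_a)$ is a finite-gap
potential for every $\tau$. We only use the equations themselves.

\begin{prop}\label{P:stationary}
A family of divisors $\sum_an_a[z_a]$ of degree $n$, with $a\in\Q^2/\Z^2$, equals
$D_\rho$ for some $\rho\in\mathcal M_n(t)$ if, and only if, it equals $D_m$ for a
locus configuration $m$.
\end{prop}

\begin{proof}
By Proposition \ref{P:flow} and analytic continuation, such a $\rho$ exists if,
and only if, (\ref{flow}) has a local solution with blocks $Q_a=z_a+N_a$, where
$N_a$ is nilpotent of size $n_a$. As $z_a''=0$, the system splits into the
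equations $N_a''=f_a(N_a)$, where
$$f_a(x)=n_a\wp_0'(x)+\sum_{b\ne a}n_b\,\wp'(x+z_a-z_b).$$
The coefficient of $x^{2j-2}$ in $f_a$ is a non zero multiple of the sum
(\ref{locus}) with weights $n_b$. We conclude by the next lemma.
\end{proof}

\begin{lem}\label{L:nilp}
Let $f(x,\sigma)$ be holomorphic near $(0,\sigma_0)$, and let $w\ge1$. The following
are equivalent:
\begin{itemize}
\item the equation $N''=f(N,\sigma)$ has a local solution by nilpotent matrices of
size $w$ such that $(N,N')$ is a Calogero--Moser pair;
\item $w=m(m+1)/2$ for an integer $m\ge1$, and the coefficients of
$1,x^2,\dots,x^{2m-2}$ in $f$ vanish identically.
\end{itemize}
\end{lem}

The proof uses the link between Calogero--Moser particles and meromorphic
solutions of a heat equation, due to Krichever \cite{Kr}, in the matrix form
introduced by Wilson \cite{Wi}. For poles of KdV solutions, triangular
multiplicities go back to \cite{AMM}.

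\begin{proof}
Assume the second condition. Lemma \ref{L:rigid}, applied to the odd part of $f$,
gives a solution with $N^{2m-1}=0$. The even part of $f$ is divisible by $x^{2m}$,
so it vanishes on $N$, and the first condition holds.

Assume now the first condition. Set $Z=N'$. The matrix $[N,Z]+I=uv$ is constant,
and we take $u$ and $v$ constant. Let $g=\sum g_jx^j$ be a primitive of $f$ in $x$,
and set
$$H=\partial_\sigma-\tfrac12\partial_x^2+\frac w{x^2}+g,\qquad G=(x-N)^{-1}.$$
Let $\mathbb K$ be the field of meromorphic germs at $\sigma_0$, and define
$$\mathcal N=\{h+vGc\ ;\ h\in\mathbb K[[x]],\ c\in\mathbb K^w,\ Zc+h(N)u=0\}.$$
This is a $\mathbb K$-vector space, with
$x^w\mathbb K[[x]]\subset\mathcal N\subset x^{-w}\mathbb K[[x]]$.

{\bf Step 1: $H$ preserves $\mathcal N$.} From $\tr(N^j[N,Z])=0$ we get
$vN^ju=\tr N^j$, so that $vG^2u=w/x^2$. Also
$$\partial_\sigma G=GZG=G^2Z-G^2uvG+G^3,\qquad\partial_x^2G=2G^3.$$
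Hence $H(vGc)=vGc'+vG^2Zc+g\,vGc$. Introduce the divided differences
$$g^{[1]}(x,y)=\frac{g(x)-g(y)}{x-y},\qquad
h^{[2]}(x,y)=\frac{h(x)-h(y)-h_x(y)(x-y)}{(x-y)^2},$$
and the scalar series $\phi_1(x)=v\,g^{[1]}(x,N)\,c$ and
$\phi_2(x)=v\,h^{[2]}(x,N)\,u$. Using $Zc=-h(N)u$, we find
$H(h+vGc)=\tilde h+vG\tilde c$ with
$$\tilde c=c'+h_x(N)u+g(N)c,\qquad
\tilde h=h_\sigma-\tfrac12h_{xx}+gh+\phi_1+\phi_2.$$
Let $\Delta$ be the derivative of $h(N+\varepsilon Z)u$ at $\varepsilon=0$. Then
\begin{align*}
Zc'+h_\sigma(N)u&=-f(N)c-\Delta,\\
Zh_x(N)u-\tfrac12h_{xx}(N)u+\phi_2(N)u&=\Delta,\\
Zg(N)c+g(N)h(N)u+\phi_1(N)u&=f(N)c.
\end{align*}
The first line is the derivative of $Zc+h(N)u=0$. The two others are checked when
$h$, respectively $g$, is a monomial, by means of
$$[N^j,Z]=\sum_{l=0}^{j-1}N^luvN^{j-1-l}-jN^{j-1}.$$
Their sum is $Z\tilde c+\tilde h(N)u=0$, as required.

{\bf Step 2: $w$ is triangular.} Set $\chi(k)=k(k-1)-2w$. If an element of
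$\mathcal N$ has order $k$ and $\chi(k)\ne0$, its image by $H$ has order $k-2$. The
least even order and the least odd order in $\mathcal N$ are therefore the two
roots of $\chi$. Call them $-m$ and $m+1$. Then $2w=m(m+1)$, and the orders which
occur are $-m,-m+2,\dots,m$ and all integers larger than $m$. Consequently
$\mathcal N$ is spanned by $x^{m+1}\mathbb K[[x]]$ and by elements
$$e_k=x^k+\sum_{d\text{ odd},\ 0<d<m-k}a_{k,d}\,x^{k+d},\qquad k=-m,-m+2,\dots,m.$$
We set $a_{k,d}=0$ outside this range, and $g_{-1}=0$.

{\bf Step 3: the odd coefficients of $g$.} Suppose that, for some odd $d$ with
$1\le d\le2m+1$, either $g_{d-2}$ or one of the $a_{k,d}$ is not zero. Take $d$
minimal. Expand $-2He_k$ on the $e_l$, the first term being $\chi(k)e_{k-2}$, and
compare the coefficients of $x^{k+d-2}$. By minimality of $d$, we get
$$\chi(k+d)\,a_{k,d}=2g_{d-2}+\chi(k)\,a_{k-2,d},\qquad k=-m,-m+2,\dots,m+1-d.$$
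We have $\chi(-m)=0$, and $\chi<0$ between its roots. By induction on $k$, the
right-hand side is a positive rational multiple of $g_{d-2}$. For $k=m+1-d$ the
left-hand side is zero. So $g_{d-2}=0$, and then all $a_{k,d}$ vanish, a
contradiction. Thus $g_1=g_3=\dots=g_{2m-1}=0$, which is the condition on $f$.
\end{proof}

\section{The geometry of locus configurations}\label{S:locus}

This section is devoted to the following statement.

\begin{thm}\label{T:locus}
The locus configurations are exactly those of type I or II.
\end{thm}

\subsection{The two types}
The equations (\ref{locus}) hold at $a$ as soon as $m$ is symmetric about $a$. A
configuration of type I is symmetric about each point of its support. These are
the Darboux--Treibich--Verdier potentials of the lattice $L$ (see \cite{Ve}).

Conversely, {\it a configuration which is symmetric about each point of its support
has type I}. Indeed, take $c\in\supp m$ and let $K$ be the lattice generated by
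$\supp m-c$. Composing symmetries shows that $m$ is periodic under $L=2K+\Z^2$, and
$K\subset\frac12L$.

A configuration of type II, with $c=0$, is symmetric about the points of $\frac12L$.
It remains to check the equation $j=1$ at $a\in L'\setminus L$. Setting
$w_1=k(k+1)/2$, we have
$$w=\mathbf 1_{L'}+w_1\mathbf 1_{\frac12L}+8w_1\mathbf 1_L.$$
The first term contributes zero by symmetry. If
$\phi(a)=\sum_{b\in L}(z_b-z_a)^{-3}$, the two others contribute
$8w_1(\phi(2a)+\phi(a))$. This vanishes, because $2a\equiv-a$ modulo $L$. The same
identity makes a point of order three a solution of a pencil of Painlev\'e VI
equations (compare \cite{BG}).

\subsection{Restriction to lines}
A periodic function $m\ge0$ on a line, with integer values and discrete support, is
{\bf balanced} when
$$\sum_{y\ne x}\frac{w(y)}{(y-x)^{2j+1}}=0\qquad
\text{for all }x\text{ and }j=1,\dots,m(x).$$
A configuration is balanced when its restriction to every affine line of $\Q^2$ is
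balanced. Letting $\tau\to i\infty$ in (\ref{locus}) gives this condition on
horizontal lines. Since (\ref{locus}) is invariant under $\SL$, locus
configurations are balanced. We will prove that balanced configurations have type
I or II.

For $m$ with finite support in $\R/\pi\Z$, set
$$U_m(x)=\sum_a\frac{m(a)(m(a)+1)}{\sin^2(x-a)}.$$
We use two known results.
\begin{itemize}
\item The function $m$ is balanced if, and only if, all eigenfunctions of
$-\partial_x^2+U_m$ are meromorphic \cite{DG}.
\item In that case $U_m=-2\partial_x^2\log W$, where $W$ is the Wronskian of
functions $\chi_j=\cos(k_jx+\theta_j)$, with integers $0<k_1<\dots<k_r$ and
$\theta_j\in\C$ \cite[Theorem 4.3]{CFV}. (A constant function can be dropped from
the Wronskian by changing the other phases.)
\end{itemize}
Write $m^-=\max(m-1,0)$. The next lemma is known for the arrangements constructed
in \cite{FJ}. Its proof is a count of real zeros of Wronskians, in the spirit of
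\cite{Ad}. In the rest of this section a prime is the derivative in $x$.

\begin{lem}\label{L:peel}
Let $m\ne0$ be balanced on $\R/\pi\Z$, and set $M=\sum m(a)$. Then $m^-$ is
balanced, and $\psi=\prod_a\sin^{m(a)}(x-a)$ satisfies
\begin{equation}\label{eigen}
-\psi''+U_{m^-}\psi=M^2\psi.
\end{equation}
\end{lem}

\begin{proof}
Let $W_j$ be the Wronskian of $\chi_1,\dots,\chi_j$, with $W_0=1$ and $k_0=0$. Set
$U_j=-2(\log W_j)''$ and $\eta_j=W_j/W_{j-1}$. The trigonometric polynomial $W_j$
has extreme frequencies $\pm(k_1+\dots+k_j)$. Counting the zeros of $W_r$ gives
\begin{equation}\label{count}
k_1+\dots+k_r=\sum_aw(a).
\end{equation}
By the Darboux--Crum formulae, $\eta_j$ is an eigenfunction for $U_{j-1}$ and
$1/\eta_j$ is one for $U_j$, both with eigenvalue $k_j^2$. The latter decays like
$e^{-k_j|\im x|}$ in both imaginary directions, which determines it up to a factor.
So if $U_j$ is real on $\R$, then $\eta_j$ is real up to a factor, and $U_{j-1}$ is
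real. All $U_j$ are thus real, and we rescale the $\eta_j$ to be real.

At a real point $a$, write the coefficient of $(x-a)^{-2}$ in $U_j$ as
$m_j(a)(m_j(a)+1)$, with $m_j(a)\ge0$. There are two cases. If $\eta_j$ has order
$m_{j-1}(a)+1$ at $a$, then $m_j(a)=m_{j-1}(a)+1$, and we say that $a$ {\it goes up}.
Otherwise $\eta_j$ has order $-m_{j-1}(a)$ and $m_j(a)=m_{j-1}^-(a)$. We then say
that $a$ {\it goes down}, provided $m_{j-1}(a)\ge1$. Set
$M_j=\sum_{a\in\R/\pi\Z}m_j(a)$.

For real $k>k_j$, define eigenfunctions for $U_j$ by $\Psi_0=e^{ikx}$ and
$\Psi_j=\Psi_{j-1}'-(\eta_j'/\eta_j)\Psi_{j-1}$. On $\R$ we have
$$\im(\overline{\Psi_j}\Psi_j')=k\prod_{1\le l\le j}(k^2-k_l^2)>0.$$
So $\Psi_j$ has order exactly $-m_j(a)$ at each real point, and its argument modulo
$\pi$ is continuous and strictly increasing. {\it This argument increases by
$(k-M_j)\pi$ over a period.} To see it by induction, consider the periodic function
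$$\frac{\Psi_j}{\Psi_{j-1}}=\frac{\Psi_{j-1}'}{\Psi_{j-1}}-\frac{\eta_j'}{\eta_j}.$$
It has positive imaginary part, except at the points which go up or down. At a
point going up, it has a simple pole with negative residue. At a point going down,
the relation
$(\eta_j\Psi_{j-1}'-\eta_j'\Psi_{j-1})'=(k_j^2-k^2)\eta_j\Psi_{j-1}$ shows that it
has a simple zero, with positive slope $(k^2-k_j^2)/(2m_{j-1}(a)-1)$. Its argument
modulo $\pi$ therefore varies by $-\pi$ for each point going up and by $\pi$ for
each point going down, in total by $(M_{j-1}-M_j)\pi$.

Now take $k=k_j$ in $\Psi_{j-1}$, and write $\eta_j=\im(\gamma\Psi_{j-1})$ with
$\gamma\in\C^*$. A point goes up exactly when the argument of $\gamma\Psi_{j-1}$
vanishes there modulo $\pi$. There are $k_j-M_{j-1}$ such points, so $M_j\le k_j$.
For each $a$, the sequence $m_j(a)$ takes all the values $1,\dots,m(a)$. Hence
$$\sum_jk_j\ge\sum_jM_j\ge\sum_aw(a).$$
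By (\ref{count}) these are equalities, and $k_r=M_r=M$. The function $\psi/\eta_r$
is then entire and bounded, hence constant. It follows that
$U_{r-1}=U_m+2(\log\psi)''=U_{m^-}$, which gives (\ref{eigen}). The eigenfunctions
for $U_{r-1}$ are meromorphic, so $m^-$ is balanced.
\end{proof}

Let $a\in\supp m$. Up to a factor, $\psi$ is the only solution of (\ref{eigen})
which vanishes at $a$. We deduce the

\begin{cor}\label{C:sym}
Let $m$ be balanced on a line. If a translation or a reflection preserves $m^-$
and sends some point of $\supp m$ into $\supp m$, then it preserves $m$.
\end{cor}

\subsection{Lines through a multiple point}
A point $a$ is {\bf multiple} when $m(a)\ge2$. Consider a line of $\Q^2$, with an
affine coordinate for which $m$ is $1$-periodic on it. The line is {\bf plain} if,
for some such coordinate, $m$ is supported in $\frac12\Z$, with $m(0)\ge2$ and
$m(0)>m(\frac12)$. It is {\bf special}, with parameter $k\ge1$, if for some such
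coordinate
\begin{equation}\label{special}
m(0)=3k+1,\qquad m(\tfrac12)=k,\qquad m(\pm\tfrac13)=1,
\end{equation}
and $m=0$ elsewhere modulo $\Z$. This is the arrangement
$\mathcal A_{(3k+1,k,1^2)}$ of \cite{FJ}.

\begin{prop}\label{P:lines}
Let $m$ be a balanced configuration. Then $m^-$ is not of type II. If $m^-$ is of
type I, every line through a multiple point of $m$ is plain or special.
\end{prop}

\begin{proof}
We treat the two cases together. In each we choose a line $\ell$ with a coordinate
$x$, put the origin of the plane at $x=0$, and denote by $K$ the lattice generated
by $\supp m^-$.
\begin{itemize}
\item {\it Case I: $m^-$ has type I.} Let $\ell$ be any line meeting $\supp m^-$. The
points of $\supp m^-$ on $\ell$ are equally spaced, with alternating values. Let $\Z$
be the set where $m^-|_\ell$ is maximal. Since $m^-$ is $2K$-periodic,
$K\cap\ell\subset\frac12\Z$.
\item {\it Case II: $m^-$ has type II.} Let $\ell$ be a line on which $m^-$ is given
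by (\ref{special}). Here $K\cap\ell=\frac16\Z$.
\end{itemize}
By Corollary \ref{C:sym}, $m$ is $1$-periodic on $\ell$. From now on sums run over
$x\in\Q/\Z$, and we apply Lemma \ref{L:peel} in the variable $\pi x$.

In the variable $\zeta=e^{2\pi ix}$, equation (\ref{eigen}) becomes an equation with
coefficients in $\Q(\zeta)$ for the polynomial $\prod(\zeta-e^{2\pi ix})^{m(x)}$.
This is its only monic polynomial solution vanishing at $1$, so it has rational
coefficients. Thus $m(x)=m_d$ only depends on the order $d$ of $x$. With $\mu$ the
M\"obius function, we can write
$$m=\sum_ec_e\,\mathbf 1_{\frac1e\Z},\qquad c_e=\sum_{j\ge1}\mu(j)\,m_{ej}\in\Z.$$

{\bf Step 1: the other lines bound $c_3$ and $c_4$.} Let $p^\alpha\in\{3,9,4,8\}$ in
case I, and $p^\alpha\in\{4,8\}$ in case II. Denote by $\Z_{(p)}$ the rationals with
denominator prime to $p$. The set $p^{-\alpha}+\Z_{(p)}$ does not meet $K\cap\ell$.
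We claim that
$$\Sigma=\{y\in\Z_{(p)}\ ;\ m(p^{-\alpha}+y)\ne0\}$$
is symmetric about each of its points.

Choose a second coordinate so that $\ell$ is the first axis and
$K=(K\cap\ell)\times\Z$. Let $h\ge1$ be an integer such that $(0,h)$ is a period of
$m$. Take $y,y'\in\Sigma$, and set $x=p^{-\alpha}+y$ and $x'=p^{-\alpha}+y'$. After
adding an integer to $y'$, we may assume $y'-y\in h\Z_{(p)}$. The line through
$(x,0)$ and $(x',h)$ then has abscissa in $p^{-\alpha}+\Z_{(p)}$ at every integral
height, so it avoids $K$. On this line $m^-=0$, and $m$ is symmetric about $(x,0)$
by Corollary \ref{C:sym}. Hence $m(2x-x',0)=m(2x-x',-h)\ne0$, which proves the
claim.

So $\Sigma/\Z$ is empty or is a coset of a finite subgroup. The sum
$$s_{p^\alpha}=\sum_{y\in\Sigma/\Z}e^{2\pi iy}=\sum_{p\nmid j}\mu(j)\,m_{p^\alpha j}$$
vanishes unless $\Sigma/\Z$ is a single point $y$. In that case $y=-y$. Thus either
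$y=0$ and the sum is $1$, or $p=3$, $y=\frac12$ and the sum is $-1$. Since
$c_3=s_3-s_9$ and $c_4=s_4-s_8$, we obtain:
\begin{enumerate}
\item[(a)] in case I, $c_3\le m_3+m_{18}\le2$;
\item[(b)] in both cases, if $c_4>0$ then $m(\frac14)=1$.
\end{enumerate}
Assume $m(\frac14)=1$. By (\ref{eigen}), $\psi''$ vanishes at this simple zero of
$\psi$. So the logarithmic derivative, which is proportional to
$\sum ec_e\cot(\pi ex)$, has no constant term at $x=\frac14$. This constant term is
$\sum_{e\text{ odd}}\pm ec_e$, and $\sum_{e\text{ odd}}c_e=m(0)-m(\frac12)$. Therefore
\begin{enumerate}
\item[(c)] if $c_4>0$, then $m(0)\equiv m(\frac12)$ modulo $2$.
\end{enumerate}

{\bf Step 2: four identities.} Set
$$P_j=\sum_xm(x)e^{2\pi ijx}=\sum_{e\mid j}ec_e,\qquad
A_j=\sum_xm(x)(m(x)-1)e^{2\pi ijx}.$$
Expanding in powers of $\zeta$, with derivatives taken in the variable $\pi x$, we
have
$$\frac{\psi'}\psi=-i\Big(M+2\sum_{j\ge1}P_j\zeta^j\Big),\qquad
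U_{m^-}=-4\sum_{j\ge1}jA_j\zeta^j.$$
The Riccati form of (\ref{eigen}) gives
$$(M-j)P_j+\sum_{0<l<j}P_lP_{j-l}=jA_j.$$
We have $P_3=P_1+3c_3$, $P_4=P_2+4c_4$ and, in both cases, $A_4=A_2$. Introduce the
integer
$$S=M-P_2=\sum_xm(x)(1-\cos4\pi x).$$
The equations for $j=1,\dots,4$ become
\begin{align}
(M-1)P_1&=A_1,\label{E1}\\
(M-2)P_2&=2A_2-P_1^2,\label{E2}\\
3c_3(M-3)&=2P_1S+3(A_3-A_1),\label{E3}\\
4c_4(M-4)&=P_2S-6c_3P_1.\label{E4}
\end{align}

{\bf Step 3: case I.} Here $A_2\ge A_1=A_3>0$, so $P_1>0$. Assume that $\ell$ is not
plain. Then $S>0$ and $M\ge4$. By (\ref{E3}) and (a), $c_3\in\{1,2\}$.

If $c_4>0$, then $M$ is even by (c). As $A_1$ is even, $P_1$ is even by (\ref{E1}),
and (\ref{E3}) forces $4\mid c_3$, which is absurd. So $c_4\le0$, and (\ref{E4})
gives $P_2S\le6c_3P_1$.

Points of order $3$ contribute $3m_3$ to $S$, and points of order $18$ contribute
$6m_{18}$. By (a), $S\ge3$ if $c_3=1$, and $S\ge9$ if $c_3=2$. Now (\ref{E3}) gives
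$P_1\le(M-3)/2$. Then (\ref{E1}) and (\ref{E2}) give
$$(M-2)P_2\ge P_1(2M-2-P_1)>\tfrac32(M-2)P_1.$$
Hence $S<4c_3$, and the only possibility is $c_3=1$, $S=3$. So $m_3=1$, and $m$ has no
other point outside $\frac12\Z$. Equation (\ref{E3}) now says $2P_1=M-3$, with
$P_1=m(0)-m(\frac12)-1$ and $M=m(0)+m(\frac12)+2$. This is $m(0)=3m(\frac12)+1$, and
$\ell$ is special.

{\bf Step 4: case II.} Here $m(0)=3k+2$, $m(\frac12)=k+1$ and $m(\pm\frac13)=2$. Thus
$S>0$, $M\ge4k+7$, and
$$A_1=8k(k+1),\qquad A_2=\tfrac54A_1,\qquad A_3=A_1+6.$$
By (\ref{E1}), $0<P_1<2k$, and so $2P_1\le4k-2\le M-9$. By (\ref{E2}),
$$(M-2)P_2=P_1\big(\tfrac52(M-1)-P_1\big)>2(M-2)P_1.$$
By (c), $c_4\le0$. Using (\ref{E4}) and then (\ref{E3}), we get
$$3c_3(M-9)\ge6c_3P_1\ge P_2S>2P_1S=3c_3(M-3)-18,$$
where the first inequality holds because $c_3\ge1$, by (\ref{E3}). The two ends give
$c_3<1$. So case II does not occur.
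\end{proof}

\subsection{Proof of Theorem \ref{T:locus}}
Let $m$ be a balanced configuration. We show by induction on $\max m$ that it has
type I or II. By Corollary \ref{C:sym}, on a line without multiple points, $m$ is
symmetric about each point of its support. This settles the case $m^-=0$.

Otherwise $m^-$ is balanced by Lemma \ref{L:peel}. By induction and Proposition
\ref{P:lines}, it has type I, and every line through a multiple point is plain or
special. If no line is special, $m$ is symmetric about each point of its support,
and has type I.

Assume that there is a special line, and take one with maximal parameter $k$. Put
the origin at one of its points of multiplicity $3k+1$. Let $K$ be the lattice
generated by the multiple points. As $m$ is symmetric about each of them, it is
$2K$-periodic. Set
$$K_3=\Z_{(3)}K,\qquad L=\{a\ ;\ m(a)=3k+1\},\qquad B=\supp m\setminus K_3.$$
On a plain or special line, the points of $K$ form $\Z$ or $\frac12\Z$, so those of
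$K_3$ form $\Z_{(3)}$. Thus $B$ does not meet plain lines, and meets special lines
along $\pm\frac13+\Z$. In particular $B$ is not empty.

Take $a\in L$ and $b\in B$. The line through $a$ and $b$ is special. By maximality
of $k$, the point $a$ is not one of its half-integers. So $a$ is one of its integers
and the parameter is $k$. It follows that
\begin{equation}\label{moves}
3(b-a)\in K,\qquad 3b-2a\in L,\qquad 2b-a\in B,\qquad 2a-b\in B.
\end{equation}

Fix $a\in L$. Replacing $b$ by $2b-a$, we get $b\in B$ such that $b-a$ has order
three in $\Q^2/2K$. For $x\in K_3$, the order of $x-a$ is prime to three. The two
classes generate a cyclic group, which lies in the image of a line through the
origin. Hence some line through $a$ meets both $b+2K$ and $x+2K$. It is special
with parameter $k$, and $a$ is one of its integers. We conclude that, for
$x\in K_3$,
$$m(x)\in\{0,k,3k+1\},\qquad m(x)\ne0\iff2x\in a+L.$$
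So $a+L$ does not depend on $a\in L$. Since $0\in L$, the set $L$ is a lattice, and
it contains $\Z^2$. Moreover $m=k$ on $\frac12L\setminus L$, and $m=0$ on
$K_3\setminus\frac12L$.

By (\ref{moves}), $B$ is contained in $\frac13L\setminus L$, is symmetric about $0$,
and is $L$-periodic. Suppose that $b,b'\in B$ are independent in
$\frac13L/L\simeq\mathbb F_3^2$. The line through $b$ and $\pm b'$ avoids $\frac12L$,
so it has no multiple point, and $2b\mp b'\in B$. Then $B=\frac13L\setminus L$. In all
cases $L'=L\cup B$ is a lattice, and $m$ has type II.\qed

\section{Proof of Theorem \ref{T:main}}

Let $\mathcal L_n$ be the set of configurations of degree $n$ of type I or II. By
Theorem \ref{T:locus}, Proposition \ref{P:stationary} and Corollary \ref{C:inj}, each
$m\in\mathcal L_n$ determines a unique $\rho_m\in\mathcal M_n(t)$ with divisor $D_m$.
The map $m\mapsto\rho_m$ is injective and equivariant, so $\rho_m$ has a finite
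orbit. We must show that every point with finite orbit is obtained in this way.

If $\nu$ is transcendental, this follows from Propositions \ref{P:height} and
\ref{P:stationary} and from Theorem \ref{T:locus}.

If $\nu$ is algebraic, then $t=(-1)^{2\nu}$ is transcendental by the
Gelfond--Schneider theorem, since $\nu$ is irrational. Choose a transcendental
$\nu_1$ such that $t_1=e^{2\pi i\nu_1}$ is also transcendental. An automorphism of
$\C$ sending $t_1$ to $t$ induces an equivariant bijection
$\mathcal M_n(t_1)\to\mathcal M_n(t)$. Let $\Gamma\subset\SL$ have finite index. The
set $\mathcal L_n^\Gamma$ of fixed configurations is finite, because only finitely
many points of $\Q^2/\Z^2$ have a $\Gamma$-orbit of size at most $n$. By the previous
case,
$$\#\mathcal M_n(t)^\Gamma=\#\mathcal M_n(t_1)^\Gamma=\#\mathcal L_n^\Gamma.$$
The injection $\mathcal L_n^\Gamma\to\mathcal M_n(t)^\Gamma$ is therefore onto.\qed

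\begin{proof}[Proof of Corollary \ref{C:finite}]
Twisting by a finite order character translates the divisor by a torsion section,
and every torsion section occurs. We may thus assume $c=0$. Then $m$ is even, so
$\rho_m$ is fixed by $-I$. The index $[L:\Z^2]$ and the values of $m$ are at most $n$,
which leaves finitely many configurations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:CM}]
A solution of (\ref{CM}) is the divisor of some $\rho\in\mathcal M_n(t)$, by the
proof of Proposition \ref{P:flow}. If it is algebraic, it has finitely many
transforms under $\SL$, and $\rho$ has a finite orbit by Corollary \ref{C:inj}. The
points $q_j$ being distinct, the configuration has type I with values $0$ and $1$.
Its support consists of one, two, three or four cosets of $L$ in $c+\frac12L$.
Three cosets form a translate of $\frac12L\setminus L$, and in the other cases we
get a translate of a lattice. Conversely, these sets are symmetric about each of
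their points, so they solve (\ref{CM}), and torsion sections are algebraic.
\end{proof}

\section{Calogero--Moser pairs}\label{S:pairs}

Let $[Q,Z]+I=uv$. The pair $(Q,Z)$ is irreducible. Indeed, given a proper non zero
invariant subspace, $uv$ would have non zero trace on it and on the quotient, and
so would have rank at least two. Wilson \cite{Wi} proved that the quadruples
$(Q,Z,u,v)$ of a given size form a smooth irreducible variety. In particular, those
for which $Q$ has simple spectrum are dense.

\subsection{Traces}

\begin{lem}\label{L:traces}
Let $(Q,Z)(\sigma)$ be a family of Calogero--Moser pairs with $Q'=Z$ and
$Z'=F(Q,\sigma)$. The function $F$ and the spectrum of $Q(\sigma)$, as a function of
$\sigma$, determine each pair up to conjugacy.
\end{lem}

\begin{proof}
We show by induction on $b$ that the data determine $\tr W$ and $vWu$ for every word
$W$ in $Q$ and $Z$ containing $b$ letters $Z$. Since
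$\tr((Q+\varepsilon Z)^j[Q,Z])=0$, we have
\begin{equation}\label{polar}
v(Q+\varepsilon Z)^ju=\tr(Q+\varepsilon Z)^j.
\end{equation}
This settles $b=0$.

Let $W$ have $a$ letters $Q$ and $b\ge1$ letters $Z$. Exchanging two adjacent letters
changes $\tr W$ and $vWu$ by known quantities, because $[Q,Z]=uv-I$. By
(\ref{polar}), both are then equal to $\tr(Q^aZ^b)$ up to known quantities. Finally,
$F(Q,\sigma)$ is a polynomial in $Q$ with known coefficients. So the derivative of
the known function $\tr(Q^{a+1}Z^{b-1})$ is $(a+1)\tr(Q^aZ^b)$ up to known
quantities, which ends the induction. An irreducible pair is determined up to
conjugacy by the traces of all words.
\end{proof}

\subsection{A rigid pair}
The count in the next proof is the dimension formula for the quiver varieties of
the cyclic quiver with two vertices.

\begin{lem}\label{L:rigid}
Let $m\ge1$, and let $f(x,\sigma)$ be holomorphic near $(0,\sigma_0)$ and odd in $x$.
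The equation $N''=f(N,\sigma)$ has a local solution of size $w=m(m+1)/2$ such that
$(N,N')$ is a Calogero--Moser pair and $N^{2m-1}=0$.
\end{lem}

\begin{proof}
On $V=\C[X,Y]/(X,Y)^m$, define $N_0$ and $Z_0$ on homogeneous elements of degree $j$
by
$$N_0=X+b_j\partial_Y,\qquad Z_0=Y-b_j\partial_X,\qquad
b_j=\frac{m(m+1)-j(j+1)}{2j(j+1)},$$
with $b_0=0$. Note that $b_m=0$. In degree $j$, the commutator $[N_0,Z_0]$ is the
scalar $(j+2)b_{j+1}-jb_j$. It equals $w-1$ for $j=0$ and $-1$ for $j\ge1$. So
$(N_0,Z_0)$ is a Calogero--Moser pair. As $N_0$ raises $\deg_X-\deg_Y$ by one,
$N_0^{2m-1}=0$.

Write $V=V_0\oplus V_1$ according to the parity of the degree. The dimensions satisfy
$d_0=\lceil m/2\rceil^2=(d_0-d_1)^2$. Let $\mathcal S$ be the set of quadruples
$(N,Z,u,v)$ such that $N$ and $Z$ exchange $V_0$ and $V_1$, $u\in V_0$, $v\in V_0^*$,
and $[N,Z]+I=uv$. These are $d_0^2+d_1^2$ equations in $4d_0d_1+2d_0$ unknowns. Their
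differentials are independent: a linear relation between them is an endomorphism
which commutes with $N$ and $Z$ and kills $u$, hence is zero by irreducibility.
Therefore $\mathcal S$ is smooth, of dimension
$$4d_0d_1+2d_0-d_0^2-d_1^2=d_0^2+d_1^2.$$
The group $\mathrm{GL}(V_0)\times\mathrm{GL}(V_1)$ has the same dimension and acts
freely, so its orbits are open and closed.

Since $f$ is odd, the solution with initial data $(N_0,Z_0)$ stays in $\mathcal S$,
with $u$ and $v$ constant. It thus stays in one orbit, and $N(\sigma)$ is conjugate
to $N_0$.
\end{proof}

\end{document}
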